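# The Plancherel formula for quantized real simple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quantum symmetric pair of finite type determines a quantization of a real simple Lie group. We find the Plancherel measure of this quantum group, for every real form and every $0<q<1$. The measure is carried by the faces of an alcove and by the discrete series of the corresponding classical centralizers. Its density is the product of a classical formal degree, a quotient of Weyl denominators and an explicit elliptic factor. The proof combines boundary Knizhnik–Zamolodchikov equations, partial traces and residue calculus.

## 1. Introduction

### 1.1. Background

Let $G$ be a simply connected complex simple Lie group with Lie algebra $\mathfrak g$. Let $G_{\mathbb R}$ be a noncompact real form with Cartan involution $\theta$ and maximal compact subgroup $K$, and write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Letzter [Let99] deformed $U(\mathfrak k)$ into a right coideal subalgebra $\mathcal B$ of $U=U_q(\mathfrak g)$. The algebraic structure of these quantum symmetric pairs is now known in detail [Kol14]. In particular, Kolb and Yakimov [KY21] found closed formulas for all their defining relations.

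The pairs were introduced in order to do harmonic analysis [Nou96, Let03]. The $\mathcal B$-invariant functions on the quantum group form an algebra $\mathscr A$, the quantum symmetric space. De Commer and Dzokou Talla [DD21, DD24, DC24a] showed that $\mathcal B$ and $\mathscr A$ generate a $*$-algebra $\mathcal D$ which quantizes $G_{\mathbb R}$. They also constructed its invariant integral and its regular representation.

### 1.2. The problem

Fix $0<q<1$. A *$K$-type* is a simple $\mathcal B$-module occurring in a finite-dimensional $U$-module of type 1. The $K$-types correspond to the irreducible representations of $K$. A *Harish-Chandra module* is a $\mathcal D$-module which is a direct sum of $K$-types.

For a $K$-type $\sigma$, the matrix-valued spherical functions of type $\sigma$ form the Hecke algebra
$$\mathbb H_\sigma=\operatorname{Hom}_{\mathcal B}(\sigma,\sigma\otimes\mathscr A).$$
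It acts on $\operatorname{Hom}_{\mathcal B}(\sigma,Y)$ for each Harish-Chandra module $Y$, and we denote the trace by $\operatorname{ch}_Y$. The Haar state of $\mathscr A$ assigns to $y\in\mathbb H_\sigma$ its constant component $y_0\in\operatorname{End}_{\mathcal B}(\sigma)=\mathbb C$.

The regular representation of $\mathcal D$ is a sum of copies of the representations $L^2_\sigma=\sigma\otimes L^2(\mathscr A)$. To decompose it, one has to express $y_0$ as an integral of irreducible unitary characters.

### 1.3. Previous results

For trivial $\sigma$ the answer is an orthogonality measure of Macdonald–Koornwinder polynomials, by work of Noumi, Dijkhuizen, Sugitani and Letzter [Nou96, NDS97, Let04]. Voigt and Yuncken [VY23] proved the Plancherel formula for complex semisimple quantum groups, where the spectrum consists of principal series alone.

For $SL(2,\mathbb R)$, the irreducible representations were classified in [DD21], and the regular representation was decomposed in [DC24b]. For general real forms, [DC24a] lists the construction of the principal series as an open problem. Gaudillot-Estrada [GE26] studied the associated motion groups as a guide to the expected representation theory.

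### 1.4. Statement of results

Write $q=e^h$ and $\hbar=h/\pi i$. Let $\mathfrak h$ be a maximally split Cartan subalgebra, identified with its dual, and let $\mathfrak a\subset\mathfrak h$ be the real Cartan subspace. Let $\Sigma^+$ be the set of positive restricted roots, with multiplicities $m_\alpha$. Put $M=Z_K(\mathfrak a)$, and let $\rho_X$ be the half sum of its positive roots. Consider the alcove
$$\mathbf A=\{x\in\mathfrak a\mid 0\le(\alpha,x)\le1\text{ for all }\alpha\in\Sigma^+\}.$$
For $x\in\mathbf A$ put $\xi=x/\hbar\in i\mathfrak a$. Let $G_x$ and $K_x$ be the centralizers of $\exp(2\pi ix)$ in $G_{\mathbb R}$ and $K$. They depend only on the relatively open face $\mathsf F$ containing $x$. The split center of $G_x$ is $\exp\mathfrak a_{\mathsf F}$, where $\mathfrak a_{\mathsf F}$ is the direction of $\mathsf F$. The formula has three ingredients.

**A)** The *Weyl denominators* are the following products over positive roots of $\mathfrak g$:
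$$D(\lambda)=\prod_{\beta}\big(q^{(\lambda,\beta)}-q^{-(\lambda,\beta)}\big),\qquad D_x(\lambda)=\prod_{(\beta,x)\in\mathbb Z}(\lambda,\beta),\qquad D^x(\lambda)=\frac{D(\xi+\lambda)}{D_x(\lambda)}.$$

**B)** For $\alpha\in\Sigma^+$ with $m_\alpha$ odd and $n\in\mathbb Z$, put
$$\mathsf t_{\alpha,n}(\nu)=\tan\pi\Big(\frac{(\nu,\alpha)-n/\hbar}{(\alpha,\alpha)}+\frac{m_{\alpha,n}}4\Big).$$
Here $m_{\alpha,n}=m_{\alpha/2}$ if $n$ is even and $\alpha/2\in\Sigma^+$, and $m_{\alpha,n}=0$ otherwise. The *elliptic factor* and its local parts are
$$\mathsf t(\nu)=\lim_{l\to\infty}\prod_\alpha\prod_{|n|\le l}\mathsf t_{\alpha,n}(\nu),\qquad \mathsf t_x(\nu)=\prod_{(\alpha,x)\in\mathbb Z}\mathsf t_{\alpha,(\alpha,x)}(\xi+\nu),\qquad \mathsf t^x(\nu)=\frac{\mathsf t(\xi+\nu)}{\mathsf t_x(\nu)}.$$

**C)** Let $\mathrm{DS}(\mathsf F)$ be the set of discrete series representations of $G_x/\exp\mathfrak a_{\mathsf F}$. Normalize the Plancherel measure $\mu_x$ of $G_x$ so that its spherical part is $|D_x(\rho_X+\nu)\mathsf t_x(\nu)|\,d\nu$ on a Weyl chamber in $i\mathfrak a$. On the family $N\otimes e^\nu$, with $N\in\mathrm{DS}(\mathsf F)$ and $\nu\in i\mathfrak a_{\mathsf F}$, it equals $d(N)\,d\nu$. This defines the *formal degree* $d(N)$. All measures $d\nu$ and $d\xi$ are Euclidean.

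Every irreducible $N$ occurs in a principal series $I_x[\eta,\nu]$, with infinitesimal character $\rho_X+\eta+\nu$; see Section 2.5. Put
$$\gamma_x(N)=D^x(\rho_X+\eta+\nu)\,\mathsf t^x(\nu),\qquad \kappa^{-1}=\int_{\mathbf A/\hbar}|D(\rho_X+\xi)\,\mathsf t(\xi)|\,d\xi .$$
For $N\in\mathrm{DS}(\mathsf F)$, the number $\gamma_x(N)$ is independent of the choice of $(\eta,\nu)$ by Lemma 5.3.

**Theorem 1.1.** *Let $0<q<1$, and let $\mathcal B$ have the standard parameters of Section 2.1.*

1. *For each face $\mathsf F$, each $x\in\mathsf F$ and each $N\in\mathrm{DS}(\mathsf F)$, there is an irreducible unitary Harish-Chandra module $\mathcal E_x(N)$ whose $K$-types are those of $\operatorname{Ind}_{K_x}^KN$. These modules are pairwise inequivalent.*

2. *For every $K$-type $\sigma$ and every $y\in\mathbb H_\sigma$,*
$$\dim_q(\sigma)\,y_0=\kappa\sum_{\mathsf F}\ \sum_{N\in\mathrm{DS}(\mathsf F)}\ \int_{\mathsf F/\hbar}\operatorname{ch}_{\mathcal E_x(N)}(y)\;d(N)\,|\gamma_x(N)|\,d\xi. \tag{1.1}$$

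3. *With respect to the measure in (1.1),*
$$L^2_\sigma\cong\int^\oplus\mathcal E_x(N)\otimes\operatorname{Hom}_{\mathcal B}(\mathcal E_x(N),\sigma).$$

The sums in (1.1) are finite for each $\sigma$, and a vertex contributes point masses. The open face gives the principal series. Its term has the shape of the formula in [VY23], with the additional factor $\mathsf t$.

The groups $G_x$ need not be Levi subgroups. For split $G_2$, one vertex has a centralizer locally isomorphic to $SL(2,\mathbb R)^2$, whose discrete series become discrete series of the quantum group.

In the Hermitian case, $\mathcal B$ belongs to a one-parameter family of $*$-coideals. We treat only its standard member.

### 1.5. Methods

The representations are constructed from the connection matrix of a differential equation on a strip. This follows the pattern of Cherednik's monodromy functor [Che91] and Lusztig's reduction theorems [Lus89] for affine Hecke algebras. The link with $\mathcal B$ is the formal comparison theorem of De Commer, Neshveyev, Tuset and Yamashita [DNTY23].

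To prove (1.1), we start from a candidate functional for the trivial $K$-type. We extend it to all $K$-types by partial traces, an idea familiar from modified traces [GKP11]. The result is a contour integral over nonunitary principal series.

Near $\xi$, this integral has the same residues as the corresponding integral for $G_x$, up to the factor $\gamma_x$. Harish-Chandra's Plancherel theorem therefore evaluates all residues. The residue calculus is modeled on [HO97, BS00].

It follows that the candidate is a trace. A short computation with the ribbon twist then identifies it with the Haar functional.

### 1.6. Organization of the paper

Section 2 fixes notation and passes to the Knizhnik–Zamolodchikov (KZ) model. Section 3 constructs the modules $\mathcal E_x(N)$. Section 4 computes partial traces on the principal series. Section 5 contains the residue calculation and the proof of Theorem 1.1.

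## 2. Quantum symmetric pairs and Harish-Chandra modules

In this section we describe Harish-Chandra modules as module functors and collect the classical facts needed later.

### 2.1. The setting

We use the conventions of [KY21], with $K_i^*=K_i$ and $E_i^*=F_iK_i$. Let $(X,\tau)$ be the Satake diagram and $\Theta=-w_X\tau$. The algebra $\mathcal B$ is generated by $E_j,F_j$ for $j\in X$, by $K_\beta$ for $\Theta\beta=\beta$, and by
$$B_i=F_i-c_iT_{w_X}(E_{\tau(i)})K_i^{-1}\qquad(i\notin X).$$
The *standard parameters* are those of the point $\mathbf t=0$ in [DNTY23]. For these, $\mathcal B$ is $*$-invariant, $|c_i|=|c_{\tau(i)}|$, and each $c_i$ is a constant times a real power of $q$.

Let $\mathcal C$ be the category of finite-dimensional unitary $U$-modules of type 1, with simple objects $V_\lambda$. Its braiding is $\hat R=\mathrm{flip}\circ R$. On a tensor product of weight vectors of weights $\lambda,\mu$, the operator $R$ acts by $q^{(\lambda,\mu)}$, up to terms which lower the first weight and raise the second. Let $\mathcal M$ be the right $\mathcal C$-module category of finite sums of $K$-types.

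Write $P$ for the weight lattice, $Q^\vee$ for the coroot lattice, and $\bar\lambda$ for the projection of $\lambda$ to $\mathfrak a_{\mathbb C}$. Put $\Lambda=(1-\Theta)P$ and $\Gamma=Q^\vee\cap\mathfrak a$. The dominant elements of $\Lambda$ form a free monoid $\Lambda^+$ spanning $\mathfrak a$. Moreover, $(\gamma,\alpha)/(\alpha,\alpha)\in\mathbb Z$ for $\gamma\in\Lambda$ and $\alpha\in\Sigma^+$ [Hel84, Ch. V].

Let $W,W_x$ be the Weyl groups of $\mathfrak g,\mathfrak g_x$. Regard the restricted Weyl groups $W^{\mathfrak a},W_x^{\mathfrak a}$ as subgroups preserving the positive roots of $M$. The alcove $\mathbf A$ is a fundamental domain for $W^{\mathfrak a}\ltimes\Gamma$, with stabilizers $W_x^{\mathfrak a}$ [Hel78, Ch. VII]. It lies in the closed alcove of $\mathfrak g$. Hence distinct points of $\mathbf A$ are not conjugate under $W\ltimes Q^\vee$.

### 2.2. Spherical vectors

Let $\ell_\lambda:V_\lambda\to\mathbb C$ be the coefficient of the highest weight vector.

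**Lemma 2.1.**

1. *A $\mathcal B$-linear map $\phi$ into $V_\lambda$ is determined by $\ell_\lambda\phi$.*
2. *The space $V_\mu^{\mathcal B}$ is zero unless $\mu\in\Lambda^+$. In that case it is spanned by a unit vector $v_\mu$, all of whose weights lie in $\Lambda$.*

*Proof.* The elements $B_i-F_i$ raise weights. By induction on height, the highest weight vector generates $V_\lambda$ over $\mathcal B$. If $\ell_\lambda\phi=0$, the orthogonal complement of the image of $\phi$ is a submodule containing this vector. This proves (1) and shows that $\dim V_\mu^{\mathcal B}\le1$.

An invariant vector has a nonzero highest component, so $\Theta\mu=-\mu$. If $\Theta\alpha_i=-\alpha_i$, then $B_i$ acts on the $i$-string through the highest weight vector by a tridiagonal matrix with zero diagonal and nonzero adjacent entries. Such a matrix is singular only in odd dimension, so $(\mu,\alpha_i^\vee)$ is even. These conditions characterize $\Lambda^+$.

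For $\mu\in\Lambda^+$, an invariant vector exists for generic $q$ by [Let03], and hence for all $q$ by semicontinuity. The last assertion holds because $\mathcal B$ is graded by $P/\Lambda$. ∎

### 2.3. The cyclotomic KZ model

Let $\Omega=\Omega^{\mathfrak k}+\Omega^{\mathfrak p}$ be the invariant tensor. Let $C$ and $C^{\mathfrak k}$ be the Casimir elements of $\mathfrak g$ and $\mathfrak k$. Subscripts indicate tensor factors.

Give $\operatorname{Rep}G$ Drinfeld's associator and the braiding $\mathrm{flip}\circ q^{\Omega}$. Then $\operatorname{Rep}K$ is a module $C^*$-category over it [Enr07, DNTY19]. Its associator $\Psi_{\sigma,V,V'}$ is the normalized transport from $w=0$ to $w=1$ for
$$\frac{dS}{dw}=\hbar\Big(\frac{2\Omega^{\mathfrak k}_{\sigma V}+C^{\mathfrak k}_V}{w}+\frac{\Omega_{VV'}}{w-1}+\frac{\Omega^{\mathfrak k}_{VV'}-\Omega^{\mathfrak p}_{VV'}}{w+1}\Big)S. \tag{2.1}$$

By [DNTY23, Theorem 3 of the introduction], this pair of categories is equivalent to $(\mathcal C,\mathcal M)$ over $\mathbb C[[h]]$, compatibly with the braidings.

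In the Hermitian case that theorem allows an additional term in (2.1), a uniquely determined multiple of $Z_V/w$, where $Z$ spans the center of $\mathfrak k$. This multiple vanishes for the standard parameters. Indeed, $\mathcal B$ is stable under a Hopf $*$-automorphism whose classical limit sends $Z$ to $-Z$. In tube type, take the sign change at the distinguished node. Otherwise, take $\tau$ composed with a suitable torus element.

We need the following specialization.

**Proposition 2.2.** *For $0<q<1$ there are compatible unitary equivalences $\operatorname{Rep}G\simeq\mathcal C$ and $\operatorname{Rep}K\simeq\mathcal M$, of braided tensor categories and of module categories. They preserve the $V_\lambda$ and the trivial $K$-type.*

*Proof.* Realize the $V_\lambda$ on fixed Hilbert spaces, with generators depending analytically on real $h$. By Lemma 2.1, the spaces $\operatorname{Hom}_{\mathcal B}(V_\lambda,V_\mu)$ have constant dimension, so they have analytic bases.

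A pair of equivalences is specified by invertible maps between the classical and quantum versions of $\operatorname{Hom}(V_\nu,V_\lambda\otimes V_\mu)$, and by invertible maps $\operatorname{Hom}_K(V_\lambda,V_\mu)\to\operatorname{Hom}_{\mathcal B}(V_\lambda,V_\mu)$. The axioms are countably many polynomial equations in these maps and their inverses, with coefficients analytic in $h$.

The system has a formal solution. By the Nullstellensatz, each finite subsystem is therefore solvable for $h$ outside a discrete set. Outside a countable set, all finite subsystems are solvable. So is the whole system, because $\mathbb C$ is uncountable.

For such $h$, choose the underlying functors to be $*$-functors. Replace their tensor and module structure maps by the unitary parts of their polar decompositions, as in [Reu23]. In each coherence identity, naturality allows the positive parts to be moved to the left, where they commute with each other. Uniqueness of polar decomposition shows that the unitary parts satisfy the same identity. The braidings intertwine the positive parts, since on both sides the adjoint of the braiding of $V,V'$ is the braiding of $V',V$.

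We thus have unitary solutions for a dense set of $h$. Each unknown matrix is then bounded, together with its inverse. A diagonal subsequence gives a unitary solution for every $h$. ∎

We identify the two models from now on.

### 2.4. Harish-Chandra modules

The algebra $\mathscr A$ is spanned by the matrix coefficients $u\mapsto\langle uv,v_\mu\rangle$. As a $U$-module it is $\bigoplus_{\mu\in\Lambda^+}V_\mu$. A Harish-Chandra module is a direct sum $Y$ of $K$-types with a $\mathcal B$-linear right action $Y\otimes\mathscr A\to Y$.

By the standard dictionary [Ost03, DY13, DD24], this is the same as a linear functor $\mathcal F$ from $\mathcal M$ to direct sums of $K$-types, with natural isomorphisms
$$c_{\sigma,V}:\mathcal F(\sigma\otimes V)\to\mathcal F(\sigma)\otimes V.$$
These must satisfy $c_{\sigma,1}=1$ and
$$\Psi_{\mathcal F(\sigma),V,V'}\,(c_{\sigma,V}\otimes1)\,c_{\sigma\otimes V,V'}=c_{\sigma,V\otimes V'}\,\mathcal F(\Psi_{\sigma,V,V'}). \tag{2.2}$$
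Here $Y=\mathcal F(1)$, and $V_\mu\subset\mathscr A$ acts by $\mathcal F(v_\mu^*)c^{-1}$. Unitary modules correspond to $*$-functors with unitary $c$.

Each $N\in\mathcal C$ is a Harish-Chandra module, with $\mathcal F(\sigma)=\sigma\otimes N$ and $c^{-1}$ given by the braiding. On it, $V_\mu$ acts by $(v_\mu^*\otimes1)\hat R_{N,V_\mu}$.

The free module $\sigma\otimes\mathscr A$ represents the functor $Y\mapsto\operatorname{Hom}_{\mathcal B}(\sigma,Y)$. Hence $\mathbb H_\sigma$ is the algebra of natural endomorphisms of this functor. We use this definition for every $\sigma\in\mathcal M$.

For $V\in\mathcal C$, let $\operatorname{Tr}_V$ be the quantum trace which closes $V$ on the right. If $e\in\operatorname{End}_{\mathcal B}(V)$ is the orthogonal projection onto a copy of a $K$-type $\sigma$, put $\dim_q\sigma=\operatorname{Tr}_V(e)>0$. The proof of Theorem 1.1 shows that this is independent of the choices.

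### 2.5. Classical principal series

The complexification of $G_x$ is connected, since $G$ is simply connected. Thus $G_x$ is in Harish-Chandra's class. It contains $M\exp\mathfrak a$.

Choose a basis $e_\beta$ of the positive restricted root spaces, consisting of real root vectors, such that $f_\beta=-\theta e_\beta$ is the dual basis. Here $\beta$ runs through $\Sigma^+$ with multiplicities. Put $k_\beta=e_\beta-f_\beta$ and $p_\beta=e_\beta+f_\beta$. Then
$$\Omega^{\mathfrak k}=\Omega^{\mathfrak m}-\tfrac12\sum k_\beta\otimes k_\beta,\qquad \Omega^{\mathfrak p}=\Omega^{\mathfrak a}+\tfrac12\sum p_\beta\otimes p_\beta. \tag{2.3}$$

Let $\eta\in P$ be dominant for $X$. The irreducible representation $\delta_\eta$ of $M$ with highest weight $\eta$ depends only on $\eta+\Lambda$, and all irreducible representations of $M$ arise in this way. Let $I_x[\eta,\nu]$ be the $(\mathfrak g_x,K_x)$-module obtained from $\delta_\eta\otimes e^{\nu+\bar\eta}$ by normalized induction. We use the minimal parabolic whose nilradical is spanned by the $f_\beta$ with $(\beta,x)=0$ and the $e_\beta$ with $(\beta,x)=1$. For $x=0$ we omit the subscript.

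We use three standard facts. The second is stated for $x=0$ and holds likewise for each $G_x$.

* **(P1)** Every irreducible module embeds in a principal series. The modules $I_x[\eta,\nu]$ and $I_x[w\eta,w\nu]$ have the same composition factors for $w\in W_x^{\mathfrak a}$ [Kna86].
* **(P2)** For sufficiently dominant $\lambda\in\Lambda^+$, there is an embedding $V_{\eta+\lambda}\subset I[\eta,\lambda+\bar\rho]$ which is bijective on any prescribed finite set of isotypic components [Kos04].
* **(P3)** The spherical Plancherel density of $G_x$ is a constant multiple of $D_x(\rho_X+\nu)\mathsf t_x(\nu)$. This is the Gindikin–Karpelevich formula after applying Euler's reflection formula [HC76, Hel84]. The function is $W_x^{\mathfrak a}$-invariant and holomorphic near $i\mathfrak a$. On $i\mathfrak a$ it has a constant phase $\zeta_{\mathsf F}$.

## 3. Representations attached to the alcove

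Fix $x\in\mathbf A$, and put $a=\exp(\pi ix)$ and $s=a^2$. We construct a Harish-Chandra module from each subquotient $N$ of a principal series of $G_x$.

### 3.1. A differential equation

Since $\theta(a)=a^{-1}$, conjugation by $a$ preserves $K_x$. For $\sigma\in\operatorname{Rep}K$, let $k\in K_x$ act on $\sigma^a$ as $aka^{-1}$. Define
$$\mathcal F_N(\sigma)=\operatorname{Ind}_{K_x}^K(\sigma^a\otimes N).$$
For $\omega\in\operatorname{Rep}K$ and $V\in\operatorname{Rep}G$, consider the finite-dimensional space
$$\mathsf E=(\omega^*\otimes\sigma^a\otimes V\otimes N)^{K_x}.$$
Let $a$ and $s$ act on the factor $V$. Frobenius reciprocity gives
$$\mathsf E=\operatorname{Hom}_K(\omega,\mathcal F_N(\sigma)\otimes V),\qquad a\mathsf E=\operatorname{Hom}_K(\omega,\mathcal F_N(\sigma\otimes V)).$$
The following operators on $\mathsf E$ have real spectrum:
$$R_0=a^{-1}(2\Omega^{\mathfrak k}_{\sigma V}+C_V^{\mathfrak k})a,\qquad R_1=2\Omega^{\mathfrak k}_{\omega^*V}+C_V^{\mathfrak k}.$$

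Decompose an operator as $T=\sum_{0\le\gamma<1}T^{(\gamma)}$, where $sT^{(\gamma)}s^{-1}=e^{2\pi i\gamma}T^{(\gamma)}$. As for trigonometric $r$-matrices [BD82], put
$$\mathcal S(T;u)=\tfrac12\coth(u/2)\,T^{(0)}+\sum_{\gamma>0}\frac{e^{\gamma u}}{e^u-1}T^{(\gamma)}.$$
Our equation is
$$\frac{dS}{du}=\hbar A(u)S,\qquad A(u)=\mathcal S(R_0;u)+\mathcal S(R_1;u-\pi i)-\Omega^{\mathfrak p_x}_{VN}. \tag{3.1}$$
By Liouville's theorem, $A$ is the only meromorphic function with the following properties:

* its poles are simple and lie in $\pi i\mathbb Z$, with residues $R_0$ at $0$ and $R_1$ at $\pi i$;
* $A(u+2\pi i)=sA(u)s^{-1}$;
* it has limits at $\operatorname{Re}u=\pm\infty$, and their average is $-\Omega^{\mathfrak p_x}_{VN}$.

As $\hbar$ is imaginary, both residues are nonresonant. There are therefore unique solutions on $0<\operatorname{Im}u<\pi$ of the form
$$S_0=\Pi_0(u)\Big(\frac{u}{2i}\Big)^{\hbar R_0},\qquad S_1=\Pi_1(u)\Big(\frac{\pi i-u}{2i}\Big)^{\hbar R_1},$$
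where $\Pi_0$ and $\Pi_1$ are holomorphic and equal to $1$ at $0$ and $\pi i$, respectively. Define
$$c=S_1^{-1}S_0\,a^{-1}.$$
This is natural in $\omega,\sigma,V,N$. It thus defines $K$-linear maps $c_{\sigma,V}:\mathcal F_N(\sigma\otimes V)\to\mathcal F_N(\sigma)\otimes V$, with $c_{\sigma,1}=1$.

We call $V$ *$\theta$-stable* if it is equipped with a compatible involution $\theta$. Every $V$ is a summand of such a module.

**Lemma 3.1.**

1. *If $V$ is $\theta$-stable and $\theta_0=a^{-1}\theta a=\theta s$, then*
$$A(-u)=-\theta_0A(u)\theta_0,\qquad A(2\pi i-u)=-\theta A(u)\theta.$$
2. *We have $2A(+\infty)=C_V+C^{\mathfrak g_x}_N-C^{\mathfrak g_x}_{V\otimes N}$.*
3. *If $N$ is unitary, then so is $c$.*

*Proof.* Part (1) follows from the characterization of $A$.

For (2), take the $s$-invariant parts in (2.3). The terms $e_\beta^2,f_\beta^2$ with $(\beta,x)=\frac12$ cancel between $R_0$ and $R_1$. We obtain
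$$\tfrac12(R_0^{(0)}+R_1^{(0)})=\Omega^{\mathfrak k_x}_{\omega^*V}+\Omega^{\mathfrak k_x}_{\sigma^aV}+C_V^{\mathfrak k_x}+\tfrac12(C_V-C_V^{\mathfrak g_x}).$$
On $K_x$-invariants, the first three terms add up to $-\Omega^{\mathfrak k_x}_{VN}$. Subtracting $\Omega^{\mathfrak p_x}_{VN}$ proves (2).

If $N$ is unitary, then $R_0,R_1$ are Hermitian and $\Omega^{\mathfrak p_x}_{VN}$ is skew-Hermitian. The characterization gives $A(-\bar u)^*=-A(u)$. Hence $S_0$ and $S_1$ are unitary on the segment $(0,\pi i)$. ∎

### 3.2. The equation on principal series

**Proposition 3.2.** *The pair $(\mathcal F_N,c)$ for $N=I_x[\eta,\nu]$ is isomorphic to the pair for $x=0$ and $N=I[\eta,\nu+\xi]$.*

*Proof.* Both functors are $\sigma\mapsto\operatorname{Ind}_M^K(\sigma\otimes\delta_\eta)$. Evaluation at the identity identifies both spaces $\mathsf E$ with $(\omega^*\otimes\sigma\otimes V\otimes\delta_\eta)^M$. In the following formulas, unmarked Lie algebra elements act on $V$. Put $b=(\beta,x)$ and
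$$Z^\pm_\beta=(k_\beta^{\omega^*}\pm k_\beta^\sigma)p_\beta+e_\beta^2-f_\beta^2.$$

If $b=0$, evaluation kills the action of $f_\beta$ on $N$. The action of $p_\beta$ on $N$ can therefore be replaced by that of $k_\beta$, which invariance moves to the other three factors. If $b=1$, the roles of $e_\beta$ and $f_\beta$ are exchanged, and $k_\beta$ acts on $\sigma^a$ as $-k_\beta^\sigma$. In the identity $p_\beta k_\beta=e_\beta^2-f_\beta^2-\beta$, the last term cancels the $\rho$-shift of normalized induction. This gives
$$\Omega^{\mathfrak p_x}_{VN}=\nu+\bar\eta-\tfrac12\sum_{b=0}Z_\beta^++\tfrac12\sum_{b=1}Z_\beta^-. \tag{3.2}$$

Apply (3.2) for $x=0$ and the parameter $\nu+\xi$. With $t=e^u$, the coefficient of (3.1) becomes
$$\begin{aligned}A(u)={}&\tfrac12\coth(u/2)R_0^\circ+\tfrac12\tanh(u/2)R_1^\circ-(\nu+\xi+\bar\eta)\\&+\sum_\beta\Big(k_\beta^\sigma\frac{tf_\beta-e_\beta}{t-1}+k_\beta^{\omega^*}\frac{tf_\beta+e_\beta}{t+1}-\frac{e_\beta^2+t^2f_\beta^2}{t^2-1}\Big).\end{aligned}\tag{3.3}$$
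Here $R_j^\circ$ is the part of $R_j$ commuting with the action of $\mathfrak a$ on $V$.

Now multiply solutions by $e^{(u-\pi i)x}$. This removes $\xi$ from (3.3), multiplies $e_\beta$ by $e^{(u-\pi i)b}$, and multiplies $f_\beta$ by its inverse. The new coefficient has the residues and quasi-periodicity required for $x$.

The summands with $0<b<1$ tend to zero at both ends. For $b=0$ and $b=1$, the averages of the two limits are $\frac12Z_\beta^+$ and $-\frac12Z_\beta^-$. By (3.2), the new coefficient is therefore the one attached to $I_x[\eta,\nu]$.

The normalized solutions become $e^{(u-\pi i)x}S_0a$ and $e^{(u-\pi i)x}S_1$. Thus $c$ is unchanged. ∎

### 3.3. The modules $\mathcal E_x(N)$

Call an entire function on $\mathfrak a_{\mathbb C}$ *moderate* if it is $O(e^{C|\operatorname{Re}\nu|})$ for some $C$. By Carlson's theorem, applied in each variable, a moderate function which vanishes on a real translate of $\Lambda^+$ is zero.

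**Proposition 3.3.** *The pair $(\mathcal F_N,c)$ is a Harish-Chandra module $\mathcal E_x(N)$. It is unitary if $N$ is. If $x=0$ and $N$ is finite-dimensional, it is the module attached to $N$ in Section 2.4.*

*Proof.* First let $x=0$ and $\dim N<\infty$. On $\mathsf E$ we have $R_1=-R_0-2\Omega^{\mathfrak k}_{VN}$. The substitution $w=\tanh(u/2)$ then turns (3.1) into (2.1), with $V'=N$.

Consider the transport $c^+$ from $0$ to $\infty$ through the upper half-plane, normalized by $w^{\hbar R_0}$ and $w^{-\hbar R_1}$. On $(1,\infty)$, the substitution $w\mapsto1/w$ gives the equation for $\Psi_{\sigma,N,V}$, up to a central term. Passing above $1$ contributes $q^{-\Omega}$. Hence
$$c^+=\Psi_{\sigma,N,V}^{-1}\,(\mathrm{flip}\circ q^{-\Omega})\,\Psi_{\sigma,V,N},$$
which is the structure map of Section 2.4.

Comparing normalizations on the imaginary axis gives $c^+=q^{R_1/2}c\,q^{R_0/2}$. This is the conjugate of $c$ by the natural automorphism $q^{(C^{\mathfrak k}_{\sigma\otimes N}-C^{\mathfrak k}_\sigma)/2}$ of $\sigma\otimes N$. The last assertion follows.

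Next let $N=I[\eta,\nu]$. Along $(0,\pi i)$, the evolution defined by (3.3) is skew-Hermitian apart from the constant term involving $\operatorname{Re}\nu+\bar\eta$. The entries of $c^{\pm1}$ are therefore moderate functions of $\nu$.

The associators in (2.2) do not depend on $\nu$. By (P2) and the finite-dimensional case, each isotypic component of (2.2) holds on a translate of $\Lambda^+$. Carlson's theorem shows that it holds for all $\nu$.

Proposition 3.2 gives (2.2) for the principal series of every $G_x$. It passes to subquotients by naturality. Unitarity follows from Lemma 3.1. ∎

### 3.4. Irreducibility

**Proposition 3.4.** *Let $N$ and $N'$ be irreducible modules for $G_x$ and $G_{x'}$, with real infinitesimal characters. Then $\operatorname{Hom}(\mathcal E_x(N),\mathcal E_{x'}(N'))$ is zero if $x\ne x'$. It equals $\operatorname{Hom}(N,N')$ if $x=x'$.*

*Proof.* Let $\phi$ be a morphism. Take $\sigma=1$ and a $\theta$-stable $V$. The components of $\phi$ at $V$ and at $1$ induce maps $\phi_0,\phi_1:\mathsf E\to\mathsf E'$. By naturality, $\phi_0$ intertwines $R_0$ and $\theta_0$, while $\phi_1$ intertwines $R_1$ and $\theta$. Compatibility with $c$ says that
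$$\Phi(u):=S_0'\phi_0S_0^{-1}=S_1'\phi_1S_1^{-1}.$$
Thus $\Phi$ is holomorphic at $0$ and at $\pi i$. By Lemma 3.1(1), it satisfies the reflection identities at both points. It therefore extends to an entire function with $\Phi(u+2\pi i)=s'\Phi(u)s^{-1}$.

The infinitesimal characters in $V\otimes N$ differ from that of $N$ by weights of $V$. Hence $A(\pm\infty)$ has real spectrum by Lemma 3.1, and so does $A'(\pm\infty)$. Since $\hbar$ is imaginary, the differential equation gives $\Phi(u)=O(e^{\varepsilon|\operatorname{Re}u|})$ on horizontal strips, for every $\varepsilon>0$.

As $s,s'$ are unitary, the entries of $\Phi$ in suitable bases have Fourier expansions in functions $e^{\gamma u}$ with real $\gamma$. The growth bound forces $\Phi$ to be constant. Consequently $\phi_1$ intertwines $s$ with $s'$, and $A$ with $A'$.

On $\operatorname{Ind}_{K_x}^K(N)\otimes V$, the operator $s$ is multiplication by the function $k\mapsto k^{-1}sk$, acting on $V$. So $\phi$ intertwines multiplication by $f(k^{-1}sk)$ and by $f(k^{-1}s'k)$, for every regular function $f$ on $G$.

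If $x\ne x'$, a class function separates $s$ from $s'$, and $\phi=0$. If $x=x'$, these functions give all $K$-finite functions on $K_x\backslash K$. By imprimitivity, $\phi$ is induced by a $K_x$-map $N\to N'$. This map commutes with $\Omega^{\mathfrak p_x}$, and hence with $\mathfrak g_x$. ∎

The representations in $\mathrm{DS}(\mathsf F)$ have real infinitesimal character. A unitary module with finite multiplicities and scalar endomorphisms is irreducible. This proves Theorem 1.1(1).

## 4. Partial traces

In this section we reduce an arbitrary $K$-type to the trivial one. The module $V$ is assumed to be $\theta$-stable.

### 4.1. Characters of principal series

For $y\in\mathbb H_V$, let $\operatorname{ch}_\eta(y;\nu)$ be its character on $\mathcal E_0(I[\eta,\nu])$.

**Lemma 4.1.** *The function $\operatorname{ch}_\eta(y;\nu)$ is a linear combination of the functions $q^{(\nu,\gamma)}$, $\gamma\in\Lambda$. Moreover, $\operatorname{ch}_{w\eta}(y;w\nu)=\operatorname{ch}_\eta(y;\nu)$ for $w\in W^{\mathfrak a}$.*

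*Proof.* By Lemma 2.1, the map $\ell=\ell_{\eta+\lambda}$ identifies $\operatorname{Hom}_{\mathcal B}(V,V_{\eta+\lambda})$ with a subspace of $V^*$. This subspace increases when $\mu\in\Lambda^+$ is added to $\lambda$: tensor on the left with $v_\mu$ and project to the Cartan component. It is therefore constant on a translate of $\Lambda^+$.

Write $y=\sum y_\mu$ with $y_\mu:V\to V\otimes V_\mu$. Triangularity of $R$ gives
$$\ell(y\phi)=\sum_\mu(\ell\phi\otimes v_\mu^*K_{\eta+\lambda})\,y_\mu.$$
The weights of $v_\mu$ lie in $\Lambda$. So the trace on this fixed subspace is a combination of the functions $q^{(\lambda,\gamma)}$, $\gamma\in\Lambda$.

By (P2), it agrees with $\operatorname{ch}_\eta(y;\lambda+\bar\rho)$. Both functions are moderate, so Carlson's theorem proves the first assertion. The second follows from (P1). ∎

### 4.2. A monodromy element

For any Harish-Chandra module, identify $\operatorname{Hom}(V,\mathcal F(1))$ with $\operatorname{Hom}(1,\mathcal F(1)\otimes V^*)$ by duality in $\mathcal C$. On this space define
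$$m=q^{C_{V^*}}\Big(c\,\mathcal F\big(q^{C^{\mathfrak k}_{V^*}}\theta\big)\,c^{-1}\,\theta\,q^{C^{\mathfrak k}_{\mathcal F(1)}}\Big)^{-1}.$$
This operator is natural in $\mathcal F$, so $m\in\mathbb H_V$.

For $\mathcal E_0(N)$, consider (3.1) with $\sigma=\omega=1$ and with $V^*$ in place of $V$. The two Casimir operators of $\mathfrak k$ above are then $R_0$ and $R_1$. Continue the solutions from $(0,\pi i)$ through $\operatorname{Re}u>0$. By Lemma 3.1(1),
$$S_0(-u)=\theta S_0(u)\theta q^{-R_0},\qquad S_1(2\pi i-u)=\theta S_1(u)\theta q^{R_1}.$$
Together with $S_0=S_1c$, these identities give
$$S_1(u+2\pi i)=S_1(u)\,q^{C_{V^*}}m^{-1}. \tag{4.1}$$

For finite-dimensional $N$, this is the clockwise monodromy of (2.1) around $w=1$. Thus $m$ is $q^{C_{V^*}}$ times the square of the braiding of $N$ and $V^*$. On a spherical constituent $V_\lambda\subset V_{\lambda'}\otimes V^*$, it acts by $q^{(\lambda+\rho)^2-(\lambda'+\rho)^2}$, where $\lambda^2=(\lambda,\lambda)$.

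For an $X$-dominant weight $\eta$ of $V$, define an operator on $\operatorname{Hom}(V,\mathcal E_0(I[\eta,\nu]))$ by
$$Q_\eta(\nu)=\prod_{\eta'\ne\eta}\frac{m-q^{e(\eta')}}{q^{e(\eta)}-q^{e(\eta')}},\qquad e(\eta')=(\rho_X+\eta+\nu-\eta')^2-(\rho_X+\eta+\nu)^2. \tag{4.2}$$
The product runs over the distinct weights $\eta'\in\eta+\Lambda$ of $V$. The functions $e(\eta')$ have distinct linear parts in $\nu$.

The classical analogue $Q_\eta^x(\nu)$ acts on $(N\otimes V^*)^{K_x}$ for $N=I_x[\eta,\nu]$. It is obtained by replacing $q^{e(\eta')}$ by $e(\eta')$, and $m$ by
$$m^x=C^{\mathfrak g_x}_{N\otimes V^*}-C^{\mathfrak g_x}_N.$$
For generic $\nu$, the module $N\otimes V^*$ is a direct sum of principal series. Indeed, the Casimir element separates the $\mathfrak a$-weights in its standard filtration. The spherical summands are copies of $I_x[0,\nu+\eta-\eta']$. On these, $m^x$ acts by $e(\eta')$, and the action of $s$ on $V^*$ is by $e^{-2\pi i(\eta',x)}$. Thus $Q^x_\eta$ projects onto the part with $\eta'=\eta$.

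### 4.3. The partial trace formula

For $y:V\to V\otimes\mathscr A$ in $\mathbb H_V$, put
$$\operatorname{ptr}(y)=(1\otimes\operatorname{Tr}_V)(\hat R_{V,\mathscr A}\,y)\in\mathscr A^{\mathcal B}=\mathbb H_1.$$
This map respects the decomposition $\mathscr A=\bigoplus V_\mu$. In particular,
$$\operatorname{ptr}(y)_0=\operatorname{Tr}_V(y_0). \tag{4.3}$$

**Proposition 4.2.** *Summing over the distinct $X$-dominant weights $\eta$ of $V$, we have*
$$D(\rho_X+\nu)\operatorname{ch}_0(\operatorname{ptr}y;\nu)=\sum_\eta D(\rho_X+\eta+\nu)\operatorname{tr}(yQ_\eta(\nu)). \tag{4.4}$$
*The same formula holds for the classical Hecke algebra*
$$\mathbb H_V^x=\operatorname{End}_{\mathfrak g_x,K_x}\big(U(\mathfrak g_x)\otimes_{U(\mathfrak k_x)}V\big),$$
*with $D_x$ and $Q_\eta^x$ in place of $D$ and $Q_\eta$.*

*Proof.* By Lemma 4.1, both sides are rational in the exponentials $q^{(\nu,\gamma)}$, $\gamma\in P$. It suffices to take $\nu=\lambda+\bar\rho$, with $\lambda\in\Lambda^+$ large and the denominators in (4.2) nonzero. By (P2), we may then use finite-dimensional modules.

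Let $y$ act on $v_\lambda\otimes1\in\operatorname{Hom}_{\mathcal B}(V,V_\lambda\otimes V)$. The hexagon identity gives
$$\operatorname{ptr}(y)\,v_\lambda=(1\otimes\operatorname{Tr}_V)\big(y\cdot(v_\lambda\otimes1)\big). \tag{4.5}$$
Decompose the identity of $V_\lambda\otimes V$ as $\sum\iota_jp_j$, where $p_j$ maps onto a simple module and $p_j\iota_k=\delta_{jk}$.

Fix $\eta$, and consider the indices for which this simple module is $V_{\lambda+\eta}$. By Section 4.2, the maps $p_j(v_\lambda\otimes1)$ form a basis of the image of $Q_\eta$. The map $\phi\mapsto(1\otimes\operatorname{Tr}_V)(\iota_j\phi)$ vanishes on the kernel of $Q_\eta$, by Schur's lemma. On the $k$-th basis element it takes the value
$$\delta_{jk}\,\frac{\dim_qV_{\lambda+\eta}}{\dim_qV_\lambda}\,v_\lambda.$$
Insert this in (4.5) and use $\dim_qV_\lambda=D(\lambda+\rho)/D(\rho)$. This proves (4.4). The classical proof is the same, with rational functions of $\nu$. ∎

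### 4.4. The weight function

The factors $\mathsf t_{\alpha,n}$ tend exponentially to $\pm i$ as $n\to\pm\infty$. Hence the product defining $\mathsf t$ converges. Each factor is $\Lambda$-periodic.

Translation by $\gamma/\hbar$, with $\gamma\in\Gamma$, shifts $n$ by $(\alpha,\gamma)$, which is even if $\alpha/2\in\Sigma^+$. It multiplies $\mathsf t$ by $(-1)^{(2\rho,\gamma)}=1$.

The product over $n$ is an odd function of $(\nu,\alpha)$. A simple restricted reflection $s_\alpha$ has length $m_\alpha+m_{2\alpha}$ in $W$. Therefore $\mathsf t(w\nu)=\det_{\mathfrak h}(w)\mathsf t(\nu)$ for $w\in W^{\mathfrak a}$.

It follows that $\Delta(\nu)=D(\rho_X+\nu)\mathsf t(\nu)$ is invariant under $W^{\mathfrak a}\ltimes\hbar^{-1}\Gamma$. By definition,
$$\Delta(\xi+\nu)=D_x(\rho_X+\nu)\mathsf t_x(\nu)\cdot D^x(\rho_X+\nu)\mathsf t^x(\nu).$$
The functions $D^x$ and $\mathsf t^x$ are holomorphic and nonzero when the imaginary part of the argument is small. The first is $W_x$-invariant. By (P3), the second is therefore $W_x^{\mathfrak a}$-invariant, and $\Delta$ is holomorphic near $i\mathfrak a$.

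Our candidate functionals are
$$\psi_1(y)=\frac1{|W^{\mathfrak a}|}\int_{i\mathfrak a/\hbar^{-1}\Gamma}\operatorname{ch}_0(y;\nu)\Delta(\nu)\,d\nu,\qquad \psi_V=\psi_1\circ\operatorname{ptr}. \tag{4.6}$$

## 5. The Plancherel formula

We now find the spectral decomposition of $\psi_V$ and identify this functional.

### 5.1. Residue calculus

A *flat* is an affine subspace $L\subset\mathfrak h$ whose direction is spanned by weights. An *elementary integral* on $L$ is a functional
$$f\longmapsto\int_{\lambda\in L,\ \operatorname{Re}\lambda=b}(r(\lambda)f)(\lambda)\,d\lambda.$$
Its coefficient $r$ is a finite sum of meromorphic functions on $L$ times constant-coefficient derivatives normal to $L$. The poles lie on a locally finite union of flats of codimension one, and miss the contour.

We consider finite sums of such integrals in two settings.

* In the *periodic setting*, we work on the torus $\mathfrak h/\hbar^{-1}Q^\vee$, and $f$ is a Laurent polynomial.
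* In the *linear setting*, all flats, including the polar ones, contain real points. The coefficients grow at most polynomially in imaginary directions, and $f$ is a polynomial times $e^{(\lambda,\lambda)}$.

Let $b_L^0$ be the point of $\operatorname{Re}L$ nearest to the origin. Choose a generic point $b_L\in\operatorname{Re}L$ close to it. Starting with the largest flats, move every contour on $L$ to $b_L$ along a generic path.

By Cauchy's theorem, crossing a polar flat produces an elementary integral on that flat. Its coefficient is formed from the Laurent coefficients of $r$ in the normal direction. After finitely many steps there is one integral on each flat. We call the result a *normal form*, with coefficients $r_L$.

**Lemma 5.1.**

1. *The germs of the $r_L$ along $\{\operatorname{Im}\lambda=\operatorname{Im}\xi\}$ depend only on the germs of the original coefficients there. They are computed by the same operations in both settings. If the original coefficients are fixed meromorphic functions times holomorphic ones, then the values of $r_L$ at generic points depend continuously on the holomorphic factors.*
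2. *In the linear setting, a functional determines its normal form for given points $b_L$.*

*Proof.* Part (1) follows from the construction, which uses only finitely many Laurent coefficients and linear combinations.

For (2), suppose that a nonzero normal form represents the zero functional. Choose $L$ of maximal dimension with $r_L\ne0$. Multiply the test functions by a polynomial vanishing to high order on all other flats with nonzero coefficient, but not identically on $L$. Multiply also by a monomial in the normal coordinates which isolates a nonzero coefficient of highest order in $r_L$.

A nonzero function of polynomial growth on the contour is then orthogonal to all polynomials times a Gaussian. This contradicts the completeness of the Hermite functions. ∎

### 5.2. The classical formula

We use Harish-Chandra's Plancherel theorem [HC76] in the following form. On a fixed finite set of $K_x$-types, $\mu_x$ is carried by finitely many families induced from discrete series. Each family has infinitesimal characters on a flat $L$ containing real points, and is unitary on the contour $\operatorname{Re}\lambda=b_L^0$. Its density is meromorphic, and is holomorphic with polynomial growth in a tube around that contour. By (P1) and induction in stages, each family embeds in a family of principal series, with a real shift of the parameter.

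Write $f^{W_x}$ for the average of $f$ over $W_x$, and $\lambda_N$ for the infinitesimal character of $N$. An integral over $\epsilon+i\mathfrak a$ will mean the average over the $W^{\mathfrak a}$-orbit of a small generic $\epsilon\in\mathfrak a$.

**Lemma 5.2.** *For $y'\in\mathbb H_V^x$ and every test function $f$ of the linear setting,*
$$\begin{aligned}\frac1{|W_x^{\mathfrak a}|}\int_{\epsilon+i\mathfrak a}\mathsf t_x(\nu)\sum_\eta\operatorname{tr}(y'Q_\eta^x(\nu))\,&(D_xf^{W_x})(\rho_X+\eta+\nu)\,d\nu\\&=\zeta_{\mathsf F}\int\operatorname{ch}_N(y')f^{W_x}(\lambda_N)\,d\mu_x(N).\end{aligned}\tag{5.1}$$

*Proof.* The operator $y'f^{W_x}$ is convolution by an $\operatorname{End}(V)$-valued spherical function $k$ on $G_x$. This function is a derivative of the heat kernel, so it decays faster than any exponential. The Plancherel integral on the right of (5.1) equals $\operatorname{tr}k(1)$.

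Contract $k(g)$ with the action of $g$ on $V$. The result is a scalar $K_x$-biinvariant function with value $\operatorname{tr}k(1)$ at the identity. Its spherical transform is the classical partial trace (4.5).

Proposition 4.2 computes this transform. To apply it at a generic $\nu$, replace $f^{W_x}$ by an invariant polynomial with the same values at the finitely many infinitesimal characters of $I_x[0,\nu]\otimes V$.

Spherical inversion and (P3) now give (5.1) with the contour $i\mathfrak a$. The full integrand is holomorphic near this contour, so it can be shifted by $\epsilon$. ∎

The right side of (5.1) is in normal form, after a small move which crosses no poles. By Lemma 5.1(2), it is the normal form of the left side.

### 5.3. Localization

Consider holomorphic families of operators on $\operatorname{Hom}_{K_x}(V,I_x[\eta,\nu])$, defined for all $\eta$ and for $|\operatorname{Im}\nu|<\varepsilon$. Call such a family *local* if it is a locally uniform limit of the actions of elements of $\mathbb H_V^x$. We use the same term for limits of natural maps between multiplicity spaces of different $K_x$-modules. Local families are closed under products and limits, and they act on subquotients.

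By Proposition 3.2, the spaces above are also the multiplicity spaces of $\mathcal E_0(I[\eta,\xi+\nu])$.

**Lemma 5.3.** *For small $\varepsilon$ the following hold.*

1. *Every $y\in\mathbb H_V$ is local.*
2. *There is a local $J$, with local inverse, such that $Q_\eta(\xi+\nu)=JQ_\eta^x(\nu)J^{-1}$.*
3. *The scalar function $D^x(\rho_X+\eta+\nu)\mathsf t^x(\nu)$ is local.*

*Proof.* The coefficient of (3.1) is natural in $N$. The normalized solutions and their inverses are obtained from it by convergent Frobenius and Picard series. Hence $c^{\pm1}$ is local. The action of $y$ is composed of $c^{-1}$ and natural maps, which proves (1).

For (2), use the equation of Section 4.2, now for the point $x$, and put $A_\infty=A(+\infty)$. There is $\gamma>0$ such that $A(u)-A_\infty=O(e^{-\gamma\operatorname{Re}u})$. By Lemma 3.1(2), the eigenvalues of $\hbar A_\infty$ have real part $O(\varepsilon)$. For small $\varepsilon$, the equation
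$$\Pi(u)=1-\hbar\int_u^{u+\infty}e^{\hbar(u-v)A_\infty}(A(v)-A_\infty)\Pi(v)e^{\hbar(v-u)A_\infty}\,dv$$
is therefore solved by a locally uniformly convergent Neumann series. Its solution is local. So is its inverse, by the adjoint equation.

The function $S_\infty=\Pi(u)e^{\hbar uA_\infty}$ solves (3.1), and uniqueness gives $\Pi(u+2\pi i)=s\Pi(u)s^{-1}$. By (4.1) and the proof of Proposition 3.2, we also have
$$S_1(u+2\pi i)=sS_1(u)q^{C_{V^*}}m^{-1}.$$
Put $J=S_1^{-1}S_\infty$. Since $2A_\infty=C_{V^*}-m^x$, comparing the two periodicity identities yields
$$m=J\,s\,q^{m^x}J^{-1}.$$
On the summand indexed by $\eta'$, the operator $sq^{m^x}$ acts by $q^{e(\eta')}$ evaluated at $\xi+\nu$. This proves the formula in (2). The categorical and classical identifications of $\operatorname{Hom}(V,\,\cdot\,)$ with $(\,\cdot\,\otimes V^*)^K$ differ by a fixed $K$-automorphism of $V$. We absorb it into $J$.

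For (3), approximate $D^x$ by $W_x$-invariant polynomials. These are the actions of central elements of $U(\mathfrak g_x)$.

Next approximate $\mathsf t^x$ by $W_x^{\mathfrak a}$-invariant polynomials $p$. Each $p$ is an element of the spherical Hecke algebra of $G_x$. It acts naturally on $(N\otimes V^*)^{K_x}$, and so defines an element of $\mathbb H_V^x$. On the summand indexed by $\eta'$, it acts by $p(\nu+\eta-\eta')$.

Since $\mathsf t^x$ is $\Lambda$-periodic, these operators converge to the scalar $\mathsf t^x(\nu)$ away from finitely many hyperplanes. By the maximum principle they converge everywhere in the tube. ∎

**Proposition 5.4.** *For $y\in\mathbb H_V$,*
$$\psi_V(y)=\sum_{\mathsf F}\zeta_{\mathsf F}\sum_{N\in\mathrm{DS}(\mathsf F)}\int_{\mathsf F/\hbar}\operatorname{ch}_{\mathcal E_x(N)}(y)\,d(N)\gamma_x(N)\,d\xi. \tag{5.2}$$
*The densities are bounded for the finitely many $N$ which contribute.*

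*Proof.* Define
$$r_\eta(\nu)=\operatorname{tr}(yQ_\eta(\nu))\,D(\rho_X+\eta+\nu)\,\mathsf t(\nu).$$
By Lemma 4.1 and Section 4.4, these functions are $\hbar^{-1}\Gamma$-periodic. They also satisfy $r_{w\eta}(w\nu)=r_\eta(\nu)$ for $w\in W^{\mathfrak a}$. In the periodic setting, consider
$$\mathcal I(f)=\frac1{|W^{\mathfrak a}|}\int_{(\epsilon+i\mathfrak a)/\hbar^{-1}\Gamma}\sum_\eta r_\eta(\nu)f^W(\rho_X+\eta+\nu)\,d\nu.$$
By (4.4) and (4.6), we have $\mathcal I(1)=\psi_V(y)$.

The coefficients of $\mathcal I$ have zero germs at imaginary points which are not $W$-conjugate to a point of $\mathbf A/\hbar$. Fix $\xi=x/\hbar$, and put
$$\tilde y=J^{-1}yJ\cdot D^x(\rho_X+\eta+\nu)\mathsf t^x(\nu).$$
This family is local by Lemma 5.3, and
$$r_\eta(\xi+\nu)=\operatorname{tr}(\tilde yQ_\eta^x(\nu))\,D_x(\rho_X+\eta+\nu)\mathsf t_x(\nu).$$

By Section 2.1, the $W$-orbit of $\xi$ meets $i\mathfrak a/\hbar^{-1}\Gamma$ in one $W^{\mathfrak a}$-orbit. That orbit has $|W^{\mathfrak a}|/|W_x^{\mathfrak a}|$ points, which contribute equally. Hence the germ of $\mathcal I$ at $\xi$ is $|W_x|/|W|$ times the germ of the left side of (5.1), with $y'=\tilde y$ and translated by $\xi$.

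Approximate $\tilde y$ by elements of $\mathbb H_V^x$, and apply Lemmas 5.1 and 5.2. The normal form of $\mathcal I$ near $\xi$ is then given by the right side of (5.1), with $y'=\tilde y$ and the same constant factor.

In particular, its coefficients contain no normal derivatives. They are holomorphic between $b_L$ and $b_L^0$, provided $b_L$ was chosen close enough. We may therefore move every contour to $b_L^0$. This represents $\mathcal I$ by a finite complex measure on the torus.

Push this measure forward by the imaginary part and then by the quotient by $W$. We obtain a measure on $\mathbf A/\hbar$ of total mass $\psi_V(y)$. The orbit of $\xi$ has $|W|/|W_x|$ points. So near $\xi$ this measure is the image of
$$\zeta_{\mathsf F}\operatorname{ch}_N(\tilde y)\,d\mu_x(N)=\zeta_{\mathsf F}\operatorname{ch}_{\mathcal E_x(N)}(y)\,\gamma_x(N)\,d\mu_x(N), \tag{5.3}$$
where $N$ is tempered and $\operatorname{Im}\lambda_N$ is small.

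Restrict to the face $\mathsf F$ containing $x$. Up to a null set, the tempered representations with $\operatorname{Im}\lambda_N\in\mathfrak a_{\mathsf F}$ are the $N\otimes e^\nu$, with $N\in\mathrm{DS}(\mathsf F)$ and $\nu\in i\mathfrak a_{\mathsf F}$. The restricted measure thus has a continuous density. Its value at $\xi$ is obtained by setting $\nu=0$. Summing over the faces gives (5.2).

Finally, (5.3) also describes the densities on the adjacent faces near $x$. It expresses them as combinations, with bounded coefficients, of a bounded number of unitary characters. Linear independence of irreducible characters, Proposition 3.4 and compactness of $\mathbf A$ give the last assertion. ∎

### 5.4. Proof of Theorem 1.1

By (5.2), each $\psi_V$ is a trace. Fix $0\ne\mu\in\Lambda^+$, and choose a $\theta$-stable $V$ containing $\mathbb C\oplus V_\mu$.

The maps $v_\mu:\mathbb C\to V_\mu$ and $V_\mu\hookrightarrow\mathscr A$ define two elements of $\mathbb H_V$. Their product in one order is $v_\mu\in\mathscr A^{\mathcal B}$, in the corner belonging to $\mathbb C$. Their product in the other order is
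$$V_\mu\longrightarrow V_\mu\otimes\mathscr A,\qquad v\longmapsto v_\mu\otimes v.$$
The partial trace of the latter is
$$\big((1\otimes\operatorname{Tr}_{V_\mu})\hat R_{V_\mu,V_\mu}\big)v_\mu=q^{(\mu,\mu+2\rho)}v_\mu.$$
The trace property therefore gives $\psi_1(v_\mu)=q^{(\mu,\mu+2\rho)}\psi_1(v_\mu)$. Hence $\psi_1(v_\mu)=0$. By (4.3),
$$\psi_V(y)=\psi_1(1)\operatorname{Tr}_V(y_0)\qquad(y\in\mathbb H_V). \tag{5.4}$$

Let $\sigma\subset V$ be a $K$-type. On the corner $\mathbb H_\sigma\subset\mathbb H_V$, the right side of (5.4) is $\psi_1(1)\dim_q(\sigma)y_0$.

The algebra $\mathbb H_\sigma$ is a $*$-algebra, being the compression of $\mathcal D$ by a minimal projection of type $\sigma$. The functional $y\mapsto y_0$ is the vector state of a unit vector in $\sigma\otimes1\subset L^2_\sigma$.

Complete $\mathbb H_\sigma$ in the representations occurring in (5.2). They have bounded dimension. By part (1) of the theorem, the nonzero ones are irreducible and pairwise inequivalent. A bounded trace on this $C^*$-algebra corresponds to a unique complex measure on its spectrum, and positive traces correspond to positive measures [Dix77, §8.8].

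The measure in (5.2) is finite and nonzero. Hence $\psi_1(1)\ne0$, and after division by $\psi_1(1)$ the measure is positive. We may therefore replace its density by the absolute value. Taking $\sigma=1$ and $y=1$ gives $|\psi_1(1)|=\kappa^{-1}$. This proves (1.1).

The vector used above is cyclic for $L^2_\sigma$. Formula (1.1) is thus the decomposition of its vector state over pairwise inequivalent irreducible representations. The corresponding decomposition of the GNS representation [Dix77, §8.6] is assertion (3). ∎

### 5.5. An example

Let $G_{\mathbb R}=SL(2,\mathbb R)$. The alcove is an interval, and both endpoints have $G_x=G_{\mathbb R}$. There are thus two copies of the discrete series, as in [DD21].

One evaluates $\kappa$ by shifting its contour through a real period of $\mathsf t$. Each of the four representations with Harish-Chandra parameter $\pm n$ then has mass
$$\tfrac14(q^{-1}-q)(q^{-n}-q^n).$$
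This can be checked directly from (1.1) with $y=1$. The $K$-type $\sigma_n$ has quantum dimension $\frac12(q^n+q^{-n})$. The types $\sigma_{n+1}$ and $\sigma_{n-1}$ occur in the same representations, except for the two with parameter $n$. The difference of their quantum dimensions is indeed twice the mass above.
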